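\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\title[The Strong Monodromy Conjecture]{The Strong Monodromy Conjecture for Divisors of Differential Linear Type}
\author{Claude}
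\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Strong Monodromy Conjecture predicts that the poles of the zeta functions of a polynomial $f$ are roots of its $b$-function. Bapat and Walters proved it for Weyl arrangements, and it is now known for all hyperplane arrangements.

We prove the conjecture, in any number of variables, whenever the annihilator of $f^s$ is generated by operators of order one. This includes all strongly Koszul free divisors and all tame locally quasi-homogeneous divisors. We treat topological, motivic, and $p$-adic zeta functions, with no primes excluded.

The main step applies to an arbitrary polynomial. It constrains the poles by the divergences of logarithmic vector fields.
\end{abstract}
\maketitle

\section{Introduction}

The $b$-function of a non-constant polynomial $f\in\bbC[x_1,\dots,x_n]$ is the monic polynomial $b_f(s)$ of least degree such that $b_f(s)f^s\in\calD[s]f^{s+1}$. Here $\calD$ is the ring of differential operators. The Strong Monodromy Conjecture of Igusa and Denef--Loeser \cite{DL92,DL98} says that the poles of the $p$-adic, topological, and motivic zeta functions of $f$ give roots of $b_f$. Classical cases are plane curves \cite{Loe88} and certain prehomogeneous vector spaces \cite{Igu84,KSZ90}.

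For hyperplane arrangements, Budur, Musta\c{t}\u{a}, and Teitler \cite{BMT11} reduced the problem to the \emph{$n/d$ conjecture}: if a product of $d$ linear forms defines an indecomposable essential arrangement in $\bbC^n$, then $-n/d$ is a root of its $b$-function. Bapat and Walters proved this for the product of the positive roots of a simple Lie algebra \cite[Theorem 1.4]{BW15}. Walther \cite{Wal17} proved it for arrangements such that the annihilator of $f^s$ is generated in order one. It was recently settled for all arrangements by Davis and Yang \cite{DY26} and by Wu \cite{Wu26}. Beyond arrangements, cones over projective hypersurfaces with isolated weighted homogeneous singularities have been studied by Bath and Veys \cite{BV26}, who prove the Strong Monodromy Conjecture for them when $n=3$, and by M.~Saito \cite{Sai26}.

In a separate part of their paper, Bapat and Walters show that the Vandermonde determinant defines a strongly Koszul free divisor. We show that this property alone implies the Strong Monodromy Conjecture, whether or not the divisor is an arrangement. In fact much less is needed.

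A vector field $\theta$ is \emph{logarithmic} if $\theta(f)=\alpha_\theta f$ for a regular function $\alpha_\theta$. Following \cite{CN09}, we say that $f$ is of \emph{differential linear type} at a point if the annihilator of $f^s$ in the analytic stalk of $\calD[s]$ is generated by the operators $\theta-s\alpha_\theta$. We do not assume that $f$ is reduced.

\begin{theorem}\label{thm:main}
Suppose that at each point of $V(f)\subset\bbC^n$, either
\begin{enumerate}
\item[(a)] $f$ is of differential linear type, or
\item[(b)] in some analytic coordinates, $f$ is a unit times a product of linear forms.
\end{enumerate}
Then the following statements hold.
\begin{enumerate}
\item Every pole of the global or of a local topological zeta function of $f$ is a root of $b_f$.
\item Over $K_0(\mathrm{Var}_{\bbC})[\bbL^{-1},(1-\bbL^{-i})^{-1}:i\geq1]$, the global and local naive motivic zeta functions of $f$ are rational in $T=\bbL^{-s}$, with denominator a product of factors $1-\bbL^{-a}T^d$ such that $b_f(-a/d)=0$.
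\item Embed the field generated by the coefficients of $f$ in any $p$-adic field $K$. For every Schwartz--Bruhat function $\Phi$ and every character $\chi$ of the group of units, the real part of each pole of $\int_{K^n}\Phi\cdot\chi(\ac f)|f|^s\,|dx|$ is a root of $b_f$.
\end{enumerate}
\end{theorem}

Alternative (b) makes the statement cover all arrangements, and it rests on the theorem of Davis--Yang and Wu. The new case is (a), whose proof does not use their work.

\begin{corollary}\label{cor:classes}
The conclusions of Theorem~\ref{thm:main} hold in each of the following cases.
\begin{enumerate}
\item The ideal $J=(f,\partial_1f,\dots,\partial_nf)$ is of linear type.
\item $f$ defines a strongly Koszul free divisor, for example a locally quasi-homogeneous free divisor.
\item $f$ is tame, strongly Euler-homogeneous, and Saito-holonomic, for example tame and locally quasi-homogeneous.
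\item $f$ is homogeneous and defines a reduced hypersurface in $\mathbb{P}^{n-1}$ with only isolated weighted homogeneous singularities, where $n$ is arbitrary.
\end{enumerate}
\end{corollary}

The reduction in \cite{BMT11} depends on the explicit resolution of an arrangement. We have no such resolution here, and we replace its numerical data by the following notion. It makes sense over any field of characteristic zero. Write $\dv(\sum a_i\partial_i)=\sum\partial_i(a_i)$.

\begin{definition}
Let $\sigma\in\bbQ$. An irreducible closed subvariety $S\subset V(f)$ is \emph{$\sigma$-balanced} if $\dv\theta+\sigma\alpha_\theta$ vanishes on $S$ for every logarithmic vector field $\theta$ that vanishes on $S$. Let $B(f)$ be the set of $\sigma$ for which such a subvariety exists.
\end{definition}

If $f$ is homogeneous of degree $d$, the Euler vector field shows that the origin can be $\sigma$-balanced only for $\sigma=-n/d$. So the next result is an extension of the $n/d$ theorem.

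\begin{theorem}\label{thm:roots}
Under the hypothesis of Theorem~\ref{thm:main}, every element of $B(f)$ is a root of $b_f$.
\end{theorem}

The main step is Theorem~\ref{thm:poles}, which shows that the poles of the zeta functions lie in $B(f)$, without assuming (a) or (b). Along a subvariety that is not balanced, we integrate a logarithmic vector field to a symmetry of an \'etale neighbourhood. This symmetry rescales the zeta integral and forces the unwanted poles to cancel. Section~\ref{sec:tuples} extends case (a) to several functions.

The use of symmetries to locate $p$-adic poles goes back to Igusa's work on prehomogeneous spaces \cite{Igu84}. Detecting the root $-n/d$ from the annihilator of $f^s$ is an idea of Walther \cite{Wal17}, and criteria for this root in terms of logarithmic vector fields appear in \cite{BV26}.

We do not prove the refined conjecture that bounds the order of a pole by the multiplicity of the root. Our motivic statement needs the elements $1-\bbL^{-i}$ to be inverted. We also leave open the case of locally quasi-homogeneous divisors that satisfy neither (a) nor (b).

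\section{Balanced subvarieties and roots of the \texorpdfstring{$b$}{b}-function}\label{sec:roots}

Let $\frakp$ be the ideal of $S$, and set $c(\theta)=\dv\theta+\sigma\alpha_\theta$. For every function $g$, we have
\begin{equation}\label{eq:leibniz}
c(g\theta)=g\,c(\theta)+\theta(g).
\end{equation}
Hence $c$ modulo $\frakp$ is $\calO$-linear on the module of logarithmic fields that vanish on $S$. This module is the kernel of a linear map $\calO^n\to\calO/(f)\oplus(\calO/\frakp)^n$, so its formation commutes with flat base change. It follows that being balanced can be tested at the generic point of $S$. It also follows that the condition passes to the components of $S$ after a field extension, and to germs of analytic vector fields.

At a point where $\theta$ vanishes, $\dv\theta$ is the trace of the linear part of $\theta$. So the value of $c(\theta)$ there does not depend on the coordinates. It is also unchanged when $f$ is multiplied by a unit.

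Finally, if $S$ is balanced, then every logarithmic field is tangent to $S$. This follows from \eqref{eq:leibniz} with $g\in\frakp$.

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Let $S$ be $\sigma$-balanced. The logarithmic fields restrict to an involutive subsheaf $\mathcal{F}$ of the tangent sheaf of $S$. Choose a point $x\in S$ near which $S$ is smooth, $\mathcal{F}$ is a subbundle, and the multiplicity of $f$ is constant along $S$. We work with analytic germs at $x$.

Suppose that (a) holds at $x$. Choose coordinates $(y,z)$ with $S=\{y=0\}$. Let $\delta$ be the class of $1$ in $\calD/(\sum\calD y_i+\sum\calD\partial_{z_j})$, so that $\calO\delta\cong\calO_S$. A logarithmic field $\theta=\sum a_i\partial_{y_i}+\sum b_j\partial_{z_j}$ has all $a_i\in(y)$. For $g=g(z)$ we therefore get
\[
(\theta-\sigma\alpha_\theta)(g\delta)=\Big(\sum_jb_j\frac{\partial g}{\partial z_j}-\Big(\sum_i\frac{\partial a_i}{\partial y_i}+\sigma\alpha_\theta\Big)g\Big)\delta.
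\]
If $\theta$ vanishes on $S$, this is zero because $S$ is balanced. The map $\theta\mapsto\theta-\sigma\alpha_\theta$ is $\calO$-linear and preserves brackets. It thus defines a flat connection on $\calO_S\delta$ along $\mathcal{F}$. By the Frobenius theorem there is a nonzero flat section $g\delta$. This section is killed by every $\theta-\sigma\alpha_\theta$, and also by $f$, since $S\subset V(f)$.

Now write $b_f(s)f^s=P(s)f^{s+1}$. By (a),
\[
b_f(s)-P(s)f\in\sum_\theta\calD[s](\theta-s\alpha_\theta).
\]
Setting $s=\sigma$ and applying this operator to $g\delta$ gives $b_f(\sigma)=0$.

Suppose instead that (b) holds at $x$. Since the multiplicity of $f$ is constant along $S$, the germ of $S$ lies in every hyperplane of the arrangement. Decompose the arrangement as a product, and let $g(y_1,\dots,y_m)$ be an indecomposable essential factor, of degree $e$. The field $\sum_{i\leq m}y_i\partial_{y_i}$ is logarithmic and vanishes on $S$, so $m+\sigma e=0$. The $n/d$ theorem of \cite{DY26,Wu26} gives $b_g(\sigma)=0$. There are points near $x$ where $y_1=\dots=y_m=0$ and the other factors are units. The local $b$-function of $f$ at such a point is $b_g$, so $b_g$ divides $b_f$.
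\end{proof}

\begin{example}
Let $\xi$ be the product of the $d$ positive roots of a simple Lie algebra of rank $n$. It defines a locally quasi-homogeneous free divisor, so it satisfies (a); see Section~\ref{sec:main}. The gradients of the basic invariants form a basis of the logarithmic fields. One of them is the Euler field, and the others vanish to order at least two at the origin. So the origin is $(-n/d)$-balanced, and we recover \cite[Theorem 1.4]{BW15}.
\end{example}

\section{Symmetries along unbalanced subvarieties}\label{sec:symmetries}

In this section $K$ is a field of characteristic zero, $t\in K^\times$, and $f\in K[x_1,\dots,x_n]$. Let $S\subset V(f)$ be an irreducible closed subvariety with ideal $\frakp$. Let $\widehat{\calO}$ be the completion of $K[x]_{\frakp}$, with maximal ideal $\frakm$ and residue field $\kappa$.

We first prove a normal form of Poincar\'e--Dulac type. At a closed point such results are well known \cite{Sai71,GS06}. We need one at the generic point of $S$, where vector fields need not be $\kappa$-linear.

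\begin{lemma}\label{lem:normal-form}
Suppose that $S$ is not $\sigma$-balanced. Then there are a $K$-algebra isomorphism $\widehat{\calO}\cong\kappa[[y_1,\dots,y_r]]$, a unit $e$, and integers $w_1,\dots,w_r,d$ with the following properties. If $y_i$ is given weight $w_i$, then every monomial of $ef$ has weight $d$. Moreover $\sum w_i+\sigma d\neq0$.
\end{lemma}

\begin{proof}
Choose a logarithmic field $\theta$ vanishing on $S$ with $\dv\theta+\sigma\alpha_\theta\notin\frakp$. By Cohen's theorem, write $\widehat{\calO}=\kappa[[y]]$ with $K\subset\kappa$. Let $z_1,\dots,z_{n-r}$ be a transcendence basis of $\kappa$ over $K$. Let $\frakg_k$ be the space of derivations $\sum a_i\partial_{y_i}+\sum b_j\partial_{z_j}$, where the $a_i$ and $b_j$ are forms in $y$ of degrees $k+1$ and $k$ respectively.

Since $\theta(\widehat{\calO})\subset\frakm$, we have $\theta=\sum_{k\geq0}\theta_k$ with $\theta_k\in\frakg_k$, and $\theta_0$ involves no $\partial_{z_j}$. Thus $\theta_0$ is given by a $\kappa$-linear endomorphism of $V=\bigoplus\kappa y_i$. Its trace $\tau$ is the residue class of $\dv\theta$. If $\alpha_0$ is the residue class of $\alpha_\theta$, then $\tau+\sigma\alpha_0\neq0$.

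Choose a $\bbQ$-linear map $\kappa\to\bbQ$ that is nonzero on $\tau+\sigma\alpha_0$. Compose it with the normalized trace $\overline{\kappa}\to\kappa$ to get a Galois-invariant $\bbQ$-linear map $\rho\colon\overline{\kappa}\to\bbQ$. After scaling, $\rho$ takes integer values on the eigenvalues of $\theta_0$ on $V$. For each integer $w$, the sum of the generalized eigenspaces for the eigenvalues $\lambda$ with $\rho(\lambda)=w$ is defined over $\kappa$. Give this subspace weight $w$. After a linear change of variables, each $y_i$ has a weight $w_i$. Then $\theta_0$ has weight zero and $\sum w_i=\rho(\tau)$.

On the forms of degree $k$ and weight $w$, every eigenvalue $\lambda$ of $\theta_0$ satisfies $\rho(\lambda)=w$. The same holds for $\operatorname{ad}\theta_0$ on the part of $\frakg_k$ of weight $w$. Indeed, $\operatorname{ad}\theta_0$ is $\kappa$-linear and preserves weights. It acts in the standard way on the subspace $\operatorname{Sym}^{k+1}V\otimes V^*$ and on the quotient $(\operatorname{Sym}^kV)^{n-r}$. In particular, both operators are invertible in every nonzero weight.

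For $k\geq1$ and $\zeta\in\frakg_k$, conjugation by $\exp\zeta$ adds $[\zeta,\theta_0]$ to $\theta_k$ and leaves the lower terms unchanged. We can therefore remove the components of nonzero weight from $\theta_1,\theta_2,\dots$ in turn. The product of these automorphisms converges $\frakm$-adically. After changing the isomorphism $\widehat{\calO}\cong\kappa[[y]]$, we may thus assume that $\theta$ has weight zero.

Similarly, let $g$ be a form of degree $k\geq1$. Multiplying $f$ by $1+g$ changes $\theta(f)/f$ by $\theta_0(g)$ and terms of higher degree. So there is a unit $e$ for which $\alpha=\theta(ef)/(ef)$ has weight zero. Its constant term is still $\alpha_0$.

Let $F_w$ be a nonzero component of $ef$ of weight $w$. Then $\theta(F_w)=\alpha F_w$. The form of lowest degree in $F_w$ is an eigenvector of $\theta_0$ with eigenvalue $\alpha_0$, and so $w=\rho(\alpha_0)$. Hence $ef$ has the single weight $d=\rho(\alpha_0)$. Finally, $\sum w_i+\sigma d=\rho(\tau+\sigma\alpha_0)\neq0$.
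\end{proof}

The weights may have either sign. For $h\notin\frakp$, write $S_h=S\setminus V(h)$, and let $dx=dx_1\wedge\dots\wedge dx_n$.

\begin{definition}
A \emph{symmetry of type $(a,d)\in\bbZ^2$ along $S_h$} consists of an affine $K$-variety $X'$, \'etale maps $\pi_1,\pi_2\colon X'\to\bbA^n_K$, and a closed subvariety $S'\subset X'$, such that:
\begin{enumerate}
\item $\pi_1$ and $\pi_2$ agree on $S'$ and map it isomorphically onto $S_h$;
\item $\pi_2^*f=u\,\pi_1^*f$ and $\pi_2^*dx=v\,\pi_1^*dx$ for regular functions $u,v$ on $X'$;
\item $u=t^d$ and $v=t^a$ on $S'$.
\end{enumerate}
\end{definition}

By shrinking $X'$, we may replace $h$ by any multiple that is not in $\frakp$.

\begin{proposition}\label{prop:symmetry}
If $S$ is not $\sigma$-balanced, then for some $h\notin\frakp$ there is a symmetry along $S_h$ of a type $(a,d)$ with $a+\sigma d\neq0$.
\end{proposition}

\begin{proof}
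Use Lemma~\ref{lem:normal-form} and set $a=\sum w_i$. Let $\varphi$ be the automorphism of $\kappa[[y]]$ that fixes $\kappa$ and sends $y_i$ to $t^{w_i}y_i$. Put $X_i=\varphi(x_i)$ and $u=t^de/\varphi(e)$. Then
\begin{equation}\label{eq:artin}
f(X_1,\dots,X_n)=uf.
\end{equation}
The form $dx$ is a unit times $dy\wedge dz$, and $\varphi$ is the identity on the residue field. Hence
\begin{equation}\label{eq:congruences}
X_i\equiv x_i,\qquad u\equiv t^d,\qquad v:=\det(\partial X_i/\partial x_j)\equiv t^a\pmod{\frakm}.
\end{equation}

By Artin's approximation theorem \cite[Theorem 1.10]{Art69}, any solution in $\widehat{\calO}$ of a system of polynomial equations over $K[x]_{\frakp}$ is congruent modulo $\frakm^2$ to a solution in the henselization. Apply this to \eqref{eq:artin}, with unknowns $X_i$ and $u$. The new solution still satisfies \eqref{eq:congruences}.

This solution is defined on an affine \'etale neighbourhood $\pi_1\colon X'\to\bbA^n_K$ that has a point $\eta'$ over $\frakp$ with residue field $\kappa$. Invert $v$, so that $\pi_2=(X_1,\dots,X_n)$ is \'etale. For a suitable $h$, the point $\eta'$ extends to a section of $\pi_1$ over $S_h$. Its image $S'$ is closed once we invert $\pi_1^*h$. By \eqref{eq:congruences}, the required identities hold at the generic point of $S'$, and hence on all of $S'$.
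\end{proof}

\section{Poles of zeta functions}\label{sec:poles}

Let $K$ be either a finite extension of $\bbQ_p$ or the field $\bbC((t))$. Let $R$ be its valuation ring, with uniformizer $t$, and write $\ac(y)=yt^{-\ord y}$. A \emph{cylinder} in $R^N$ is the preimage of a subset of some $(R/t^m)^N$. If $K=\bbC((t))$, this subset must be constructible. Cylinders form a Boolean algebra, and a condition $\ord g\geq m$ with $g$ a polynomial over $K$ defines a cylinder.

In the $p$-adic case, let $\calM=\bbC$, let $\bbL$ be the cardinality of $R/t$, let $\mu$ be Haar measure, and fix a character $\chi$ of $R^\times$. In the other case, let $\calM$ be the localized Grothendieck ring in Theorem~\ref{thm:main}, let $\mu$ be the motivic measure, and let $\chi=1$. We normalize so that $\mu(R^n)=1$. In both cases, $1-\bbL^i$ is a unit of $\calM$ for $i\neq0$.

Fix a non-constant $f\in K[x_1,\dots,x_n]$. For a cylinder $A\subset R^n$, set
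\[
Z_A=\int_A\chi(\ac f)\,T^{\ord f}\,d\mu\in\calM[[T]].
\]
Compute $B(f)$ over $K$. Let $\Lambda\subset\calM((T))$ be the ring generated by $\calM[T^{\pm1}]$ and the inverses of the elements $1-\bbL^{-a}T^d$ with $d\neq0$ and $-a/d\in B(f)$. In this section we prove the following.

\begin{theorem}\label{thm:poles}
If $B(f)\neq\bbQ$, then $Z_A\in\Lambda$ for every cylinder $A\subset R^n$.
\end{theorem}

We need two standard facts about cylinders.

\begin{lemma}\label{lem:compact}
Consider countably many subsets of $R^N$, each of which is a cylinder or the zero set of a polynomial over $K$. If their intersection is empty, then so is the intersection of finitely many of them.
\end{lemma}

\begin{proof}
A zero set is a countable intersection of cylinders. So it suffices to find a common point in a decreasing sequence of nonempty cylinders. In the $p$-adic case we use compactness. In the other case, the reductions modulo $t$ form a decreasing sequence of nonempty constructible sets. They have a common point because $\bbC$ is uncountable. Restrict to the fibre over this point, repeat modulo $t^2$, and continue.
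\end{proof}

\begin{lemma}\label{lem:change}
Let $X'\subset\bbA^N_K$ be a closed subvariety, and let $\pi_1,\pi_2\colon X'\to\bbA^n_K$ be \'etale coordinate projections with $\pi_2^*dx=v\,\pi_1^*dx$. Let $E$ be the intersection of $X'(K)$ with a cylinder in $R^N$. Suppose that $\pi_1$ and $\pi_2$ are injective on $E$, and that $\ord v=a$ on $E$. Then $\pi_1(E)$ and $\pi_2(E)$ are cylinders, and $\mu(\pi_2(E))=\bbL^{-a}\mu(\pi_1(E))$.
\end{lemma}

\begin{proof}
In the $p$-adic case, $E$ is compact and open in the manifold $X'(K)$, and this is the usual change of variables formula.

Let $K=\bbC((t))$. Apply N\'eron smoothening \cite[\S3.1, Theorem 3]{BLR90} to the closure of $X'$ in $\bbA^N_R$. We get a smooth $R$-scheme $\mathcal{X}$ with generic fibre $X'$ and with $\mathcal{X}(R)=X'(K)\cap R^N$. The maps $\pi_i$ extend to $\mathcal{X}$, and $E$ is a cylinder in $\mathcal{X}(R)$.

The order of the Jacobian of $\pi_1$ is bounded on $\mathcal{X}(R)$, since $\pi_1$ is \'etale on the generic fibre. After partitioning $E$, we may assume that this order is a constant $e_1$. The order for $\pi_2$ is then $e_2=e_1+a$. The images $\pi_i(E)$ are cylinders by Hensel's lemma and Chevalley's theorem. The motivic change of variables formula for a map that is injective on a cylinder \cite[Theorem 3.2 and Lemma 9.2]{Loo02} gives $\mu(\pi_i(E))=\bbL^{-e_i}\mu_{\mathcal{X}}(E)$.
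\end{proof}

The next proposition turns a symmetry into an identity between zeta functions.

\begin{proposition}\label{prop:tube}
Suppose that there is a symmetry of type $(a,d)$ along $S_h$. Let $A\subset R^n$ be a cylinder such that $h$ has no zero on $C=A\cap S(K)$. Then there are cylinders $A_1,A_2$ with $C\subset A_i\subset A$ and
\[
Z_{A_2}=\bbL^{-a}T^dZ_{A_1}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compact}, $\ord h$ is bounded above on $C$. So every regular function on $S_h$ is bounded in absolute value on $C$. Let $C'\subset S'(K)$ be the lift of $C$. Choose a closed embedding $X'\subset\bbA^N_K$ whose coordinates include the components of $\pi_1$ and $\pi_2$. After rescaling the other coordinates, we have $C'\subset R^N$.

Let $g_1,\dots,g_l$ generate the ideal of $S'$, and set
\[
E_m=\{x'\in X'(K)\cap R^N\mid\pi_1(x')\in A\text{ and }\ord g_i(x')\geq m\text{ for all }i\}.
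\]
These sets decrease, and their intersection is $C'$. By Lemma~\ref{lem:compact}, a cylinder that contains $C'$ contains $E_m$ for large $m$. Choose $j\geq1$ so that $\chi$ is trivial on $1+t^jR$. For large $m$, every $x'\in E_m$ then satisfies
\[
\pi_2(x')\in A,\qquad\ord v(x')=a,\qquad u(x')\in t^d(1+t^jR).
\]

Since $\pi_i$ is \'etale, the diagonal is open in $X'\times_{\bbA^n}X'$. Its complement $\Gamma_i$ is therefore closed in $\bbA^{2N}_K$. The set $\Gamma_i(K)$ does not meet $C'\times C'$, so by Lemma~\ref{lem:compact} it does not meet $E_m\times E_m$ for large $m$. That is, $\pi_1$ and $\pi_2$ are injective on $E_m$.

Fix such an $m$ and put $A_i=\pi_i(E_m)$. On $E_m$, away from the zeros of $\pi_1^*f$, we have
\[
\ord\pi_2^*f=d+\ord\pi_1^*f,\qquad\chi(\ac\pi_2^*f)=\chi(\ac\pi_1^*f).
\]
Apply Lemma~\ref{lem:change} first to $E_m$, and then to its subsets on which $\ord\pi_1^*f$ and $\chi(\ac\pi_1^*f)$ take given values. This proves the proposition.
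\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
Call a closed subset $Y$ of the scheme $V(f)$ \emph{admissible} if $Z_A\in\Lambda$ for every cylinder $A$ disjoint from $Y(K)$. If $f$ has no zero on $A$, then $Z_A$ is a Laurent polynomial by Lemma~\ref{lem:compact}. So $V(f)$ is admissible. Let $Y$ be a minimal admissible set. We must show that $Y$ is empty.

Suppose that $S$ is an irreducible component of $Y$. Write $\beta_{a,d}=1-\bbL^{-a}T^d$. We claim that there are one or two symmetries along an open subset of $S$ whose elements $\beta_{a,d}$ generate the unit ideal of $\Lambda$.

Apply Proposition~\ref{prop:symmetry} with any $\sigma\notin B(f)$. This gives a symmetry of type $(a,d)\neq(0,0)$. If $d=0$, or if $-a/d\in B(f)$, then $\beta_{a,d}$ is a unit. Otherwise, apply the proposition again with $\sigma=-a/d$. This gives a symmetry of type $(a',d')$ with $a'd\neq ad'$. Modulo $\beta_{a,d}$ and $\beta_{a',d'}$, we have
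\[
\bbL^{ad'}\equiv T^{dd'}\equiv\bbL^{a'd}.
\]
So the ideal they generate contains the unit $1-\bbL^{a'd-ad'}$. This proves the claim.

Choose a common $h$ for these symmetries that also vanishes on the other components of $Y$. Let $A$ be a cylinder disjoint from $(Y\cap V(h))(K)$. Then $A\cap Y(K)=A\cap S(K)$, and $h$ has no zero on this set. For each of our symmetries, take $A_1$ and $A_2$ from Proposition~\ref{prop:tube}. The cylinders $A\setminus A_i$ are disjoint from $Y(K)$. In the $\Lambda$-module $\calM((T))/\Lambda$ we therefore have
\[
Z_A=Z_{A_2}=\bbL^{-a}T^dZ_{A_1}=\bbL^{-a}T^dZ_A.
\]
Thus $\beta_{a,d}Z_A\in\Lambda$ for each symmetry, and the claim gives $Z_A\in\Lambda$. Hence $Y\cap V(h)$ is admissible, which contradicts the minimality of $Y$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k\subset\bbC$ be the field generated by the coefficients of $f$. Let $K\supset k$ be a $p$-adic field or $\bbC((t))$. Since $k$ is finitely generated and $K$ has the cardinality of $\bbC$, there is an embedding of abstract fields $K\to\bbC$ over $k$. By Section~\ref{sec:roots}, a $\sigma$-balanced subvariety over $K$ gives one over $\bbC$. So by Theorem~\ref{thm:roots}, the set $B(f)$ computed over $K$ consists of roots of $b_f$. In particular it is finite, and Theorem~\ref{thm:poles} applies.

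Taking $K=\bbC((t))$ and $A=R^n$ or $A=x+tR^n$ gives (2). A Schwartz--Bruhat function is a linear combination of characteristic functions of compact open sets. These sets lie in $R^n$ after a rescaling of the variables, which does not change $B(f)$. This gives (3).

For (1), take a log resolution of $f$, with divisors $E_i$, numerical data $(N_i,\nu_i)$, and strata $E_I^\circ$. In the local case, intersect the strata with the fibre over $x$. The formulas of Denef and Loeser \cite{DL92,DL98} read
\[
Z_A=\bbL^{-n}\sum_I[E_I^\circ]\prod_{i\in I}\frac{\bbL-1}{\bbL^{\nu_i}T^{-N_i}-1},\qquad
Z_{\mathrm{top}}(s)=\sum_I\chi_{\mathrm{top}}(E_I^\circ)\prod_{i\in I}\frac{1}{N_is+\nu_i}.
\]
For real $w>1$, evaluating the Hodge--Deligne polynomial at $(w,w)$ defines a ring homomorphism $\calM\to\mathbb{R}$ with $\bbL\mapsto w^2$. Apply it to $Z_A$ and set $T=w^{-2s}$. By (2), the real parts of the poles of the resulting function $Z_w(s)$ are roots of $b_f$.

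Suppose that $s_0=-\nu_i/N_i$ is not a root. On a small closed disc centred at $s_0$, independent of $w$, every $Z_w$ is holomorphic. As $w\to1$, the formulas show that $Z_w\to Z_{\mathrm{top}}$ uniformly on the boundary circle. So the integral of $(s-s_0)^jZ_{\mathrm{top}}(s)$ around this circle vanishes for all $j\geq0$, and $s_0$ is not a pole.
\end{proof}

We recall the terms used in Corollary~\ref{cor:classes}. Filter $\calD[s]$ so that $s$ and the $\partial_i$ have order one, with associated graded ring $\calO[\xi,s]$. Let $I\subset\calO[\xi,s]$ be generated by the homogeneous elements that vanish under $\xi_i\mapsto\partial_if$, $s\mapsto f$. Let $I_1\subset I$ be generated by the symbols of the operators $\theta-s\alpha_\theta$. The ideal $J$ is of \emph{linear type} if $I=I_1$. A reduced divisor is \emph{strongly Koszul free} if the logarithmic fields locally have a basis $\theta_1,\dots,\theta_n$ such that the symbols of the $\theta_i-s\alpha_{\theta_i}$, followed by $f$, form a regular sequence.

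The polynomial $f$ is \emph{tame} if the module of logarithmic $p$-forms has projective dimension at most $p$ for all $p$. It is \emph{strongly Euler-homogeneous} if at each point of $V(f)$ some vector field vanishing there satisfies $\theta(f)=f$. It is \emph{Saito-holonomic} if the partition into integral manifolds of the logarithmic fields is locally finite.

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
In each case, standard results show that (a) holds at every point.

In case (1), the symbol of an operator that kills $f^s$ lies in $I=I_1$, and (a) follows by induction on the order; see \cite{CN02,CN09}.

In case (2), the ideals $I$ and $I_1$ agree after inverting $f$, and $f$ is a non-zerodivisor modulo $I_1$. So $I=I_1$. Locally quasi-homogeneous free divisors are strongly Koszul by \cite{CN02,Nar15}.

In case (3), condition (a) is Walther's theorem \cite[Theorem 3.26]{Wal17}.

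In case (4), $J$ is generated by the $n$ partial derivatives. If the projective hypersurface is smooth, they form a regular sequence and $J$ is of linear type. Otherwise $J$ has height $n-1$. It is generated by $n-1$ elements at each minimal prime, because the singularities are weighted homogeneous. Take general linear combinations $g_1,\dots,g_n$ of the partial derivatives. Then $G=(g_1,\dots,g_{n-1})$ is a complete intersection that agrees with $J$ at those primes. At each associated prime of $G$, the element $g_n$ is either a unit or a member of $G$. Hence $G:g_n^2=G:g_n$. So $g_1,\dots,g_n$ is a $d$-sequence, and an ideal generated by a $d$-sequence is of linear type \cite{Hun80}.
\end{proof}

\section{Several functions}\label{sec:tuples}

Let $F=(f_1,\dots,f_r)$ be a tuple of non-constant complex polynomials, with product $f$, and write $F^s=\prod f_j^{s_j}$. The Bernstein--Sato ideal of $F$ consists of the $b\in\bbC[s_1,\dots,s_r]$ with $bF^s\in\calD[s_1,\dots,s_r]fF^s$. It is nonzero. Let $W\subset\bbC^r$ be its zero locus. The multivariable Strong Monodromy Conjecture \cite{Bud15} predicts that $W$ contains the polar hyperplanes of the zeta functions of $F$.

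A logarithmic field for $f$ is logarithmic for each $f_j$. We now let $\alpha_\theta$ be the vector $(\theta(f_j)/f_j)_j$. For $K$ as in Theorem~\ref{thm:main} and a cylinder $A$, set
\[
Z_A=\int_A\prod_j\chi_j(\ac f_j)\,T_j^{\ord f_j}\,d\mu.
\]
For $d\in\bbZ^r$, write $\beta_{a,d}=1-\bbL^{-a}T_1^{d_1}\cdots T_r^{d_r}$.

\begin{theorem}
Suppose that at every point, the annihilator of $F^s$ is generated by the operators $\theta-s\cdot\alpha_\theta$. Then $Z_A$ is a Laurent polynomial divided by a product of factors $\beta_{a,d}$, with $d\neq0$, whose hyperplanes $\{a+s\cdot d=0\}$ lie in $W$.
\end{theorem}

By a theorem of Bath \cite{Bat20}, the hypothesis holds whenever $f$ is tame, strongly Euler-homogeneous, and Saito-holonomic.

\begin{proof}
For $\sigma\in\bbQ^r$, define balanced subvarieties using $\dv\theta+\sigma\cdot\alpha_\theta$. Case (a) of the proof of Theorem~\ref{thm:roots} shows that no subvariety is $\sigma$-balanced if $\sigma\notin W$. In Lemma~\ref{lem:normal-form}, once $\theta$ has weight zero, we choose a unit and obtain a weight $d_j$ for each $f_j$ separately. In Proposition~\ref{prop:symmetry} we use the $r$ equations $f_j(X)=u_jf_j$. So for each rational $\sigma\notin W$ and each $S$, there is a symmetry of a type $(a,d)\in\bbZ\times\bbZ^r$ with $a+\sigma\cdot d\neq0$. Proposition~\ref{prop:tube} holds for it with the same proof.

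Let $\Lambda$ be the localization of $\calM[T_1^{\pm1},\dots,T_r^{\pm1}]$ at the factors allowed in the statement. Every $\beta_{a,d}$ with $d\neq0$ is a non-zerodivisor on $\calM[[T_1,\dots,T_r]][(T_1\cdots T_r)^{-1}]$. To see this, look at lowest terms for a positive grading in which $T^d$ has nonzero degree. We may thus work in the total ring of fractions of this ring.

Follow the proof of Theorem~\ref{thm:poles}. A first symmetry has type $(a,d)\neq0$, and we are done if $\beta=\beta_{a,d}$ is a unit of $\Lambda$. Otherwise $d\neq0$, and the hyperplane $a+s\cdot d=0$ has a rational point outside $W$. This point gives a second symmetry, whose type $(a',d')$ is not proportional to $(a,d)$. Put $\beta'=\beta_{a',d'}$. As before, $\beta Z_A$ and $\beta'Z_A$ lie in $\Lambda$.

If $d'\in\bbQ d$, then $\beta$ and $\beta'$ generate the unit ideal, as in Section~\ref{sec:poles}. If not, the Laurent polynomial ring modulo $\beta$ has a $\bbZ$-grading in which $T^{d'}$ has positive degree. In both cases $\beta'$ acts injectively on $\Lambda/\beta\Lambda$. The identity $\beta'(\beta Z_A)=\beta(\beta'Z_A)$ then shows that $\beta Z_A\in\beta\Lambda$. So $Z_A\in\Lambda$, and the induction concludes as before.
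\end{proof}

\end{document}
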